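\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ext}{\mathcal{E}xt}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fb}{\mathfrak{b}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{oss}[teo]{Remark}

\begin{document}

\title{The Kodaira problem is not a symplectic problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
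We construct compact K\"ahler manifolds which are symplectomorphic, and in particular diffeomorphic, to projective manifolds, but which cannot be deformed to any projective manifold. Unlike the known counterexamples to the Kodaira problem, they carry no topological obstruction.

The examples exist in each dimension $n\geq 6$. If deformations are taken through K\"ahler manifolds, there are simply connected examples in each dimension $n\geq 5$.
\end{abstract}

\maketitle

\section{Introduction}

The Kodaira problem asks which compact K\"ahler manifolds can be deformed to projective ones. All of them can in dimension two, by Kodaira (\cite{kod}), and in dimension three, by Lin (\cite{lin}).

Voisin (\cite{v1}) found counterexamples in every dimension $n\geq 4$. Further ones are due to Oguiso (\cite{og}, cf. \cite{wang}), and Voisin later showed that bimeromorphic modifications and singular specializations do not help either (\cite{v2}, \cite{v3}).

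In all these examples the obstruction is topological: the manifold does not have the cohomology ring of a projective manifold. This leaves open whether topology is the only obstacle. If a compact K\"ahler manifold is diffeomorphic to a projective manifold, can it be deformed to one? Can it, at least, if the diffeomorphism carries a K\"ahler form to a K\"ahler form?

The known examples of diffeomorphic algebraic surfaces which are not deformation equivalent, such as Manetti's (\cite{man}), do not decide these questions, since there both deformation classes are algebraic.

Our main result is that both questions have a negative answer. To our knowledge, these are the first counterexamples to the Kodaira problem which have the diffeomorphism type of a projective manifold.

By {\em deformation equivalence} we mean the equivalence relation generated by being fibres of one proper holomorphic submersion over a disc $\Delta$. We speak of {\em K\"ahler deformation equivalence} if all the fibres are required to be K\"ahler. We construct compact K\"ahler $n$-folds $V_n$, for $n\geq 6$, and simply connected compact K\"ahler $n$-folds $X_n$, for $n\geq 5$, and we prove the following two theorems.

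\medskip

{\bf Theorem \ref{nondef}.} {\em
\begin{enumerate}
\item No compact complex manifold which is deformation equivalent to $V_n$ is projective, or even Moishezon.
\item No manifold which is K\"ahler deformation equivalent to $X_n$ is projective.
\end{enumerate}}

{\bf Theorem \ref{symp}.} {\em Let $X$ be one of the manifolds $V_n$, $X_n$. There are a projective manifold $Y$ and K\"ahler forms $\omega_X$, $\omega_Y$ such that $(X,\omega_X)$ and $(Y,\omega_Y)$ are symplectomorphic.}

\medskip

The examples are projectivized sums of line bundles, and they come from a $3$-dimensional torus $T$ with an automorphism of order three. The idea of rigidifying a $3$-torus by line bundles which are built into a projective bundle is due to Demailly, Eckl and Peternell (\cite{dep}). They showed, however, that a $3$-torus made rigid by three line bundles is algebraic. So is a torus made rigid by a finite group (\cite{cd}). We impose the two kinds of conditions together. This forces a non-CM number field to act on the torus, which is the mechanism of non-algebraicity used in \cite{v1}.

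The new point is that the line bundles can be hidden from the topology. The symplectic type of the projectivization depends only on the topological type of their direct sum. By an identity in $\Z[\sqrt[3]{2}]$, this sum is topologically a sum of powers of a single line bundle, and a single line bundle survives on nearby abelian varieties. Since no topological invariant can now remember the original line bundles, we have to follow them analytically through every deformation and every limit. This takes up most of the paper.

In section 2 we define the examples. In section 3 we show that a certain flag of subbundles persists in families of projective fibrations over tori, and in section 4 we deduce Theorem \ref{nondef}. Section 5 contains the proof of Theorem \ref{symp}, and section 6 lists what remains open.

\section{The examples.}

Let $\zeta=e^{2\pi i/3}$ and $\delta=\sqrt[3]{2}\in\R$, and set
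$$K=\Q(\zeta),\qquad M=K(\delta),\qquad \Lambda=\Z[\zeta,\delta].$$
For $k\in\Z/3$ let $\sigma_k$ be the $K$-automorphism of $M$ with $\sigma_k(\delta)=\zeta^k\delta$. The $\sigma_k$ extend to coordinates $z_0,z_1,z_2$ which identify $\Lambda_\R=\Lambda\otimes\R$ with $\C^3$.

We let $T$ be the torus $\Lambda_\R/\Lambda$, with the complex structure whose holomorphic coordinates are
$$(w_0,w_1,w_2)=(z_0,\bar z_1,\bar z_2).$$
Multiplication by $\zeta$ is an automorphism $g$ of $T$, with eigenvalues $(\zeta,\bar\zeta,\bar\zeta)$ and $27$ fixed points. Let $G=\langle g\rangle$, and let $q:T\to W=T/G$ be the quotient map.

For $a\in\Z[\delta]$ consider the Hermitian form
$$H_a(z,z')=\sum_k\sigma_k(a)\,z_k\,\overline{z'_{-k}}.$$
For $u,v\in M$ we have $H_a(u,v)={\rm Tr}_{M/K}(au\bar v)$, and this lies in $3\Z[\zeta]$ if $u,v\in\Lambda$. Hence the $G$-invariant real $2$-form
$$\eta_a=-\frac{2}{\sqrt3}\,{\rm Im}\,H_a=\sum_k\sigma_k(a)\,e_k,\qquad e_k=\frac{i}{\sqrt3}\,dz_k\wedge d\bar z_{-k},$$
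defines a class in $3H^2(T,\Z)$.

\begin{lem}\label{torus}
\begin{enumerate}
\item The class $\eta_a$ has type $(1,1)$ on $T$. If $a<0$, then $H^1(T,L)=0$ for every line bundle $L$ with $c_1(L)=\eta_a$.
\item Every proper analytic subset of $T$, or of $W$, is finite. In particular $T$ and $W$ are not Moishezon.
\item Let $a,b\in\Z[\delta]$ be linearly independent over $\Q$. Only finitely many linear complex structures on $\Lambda_\R$ commute with $g$ and make both $\eta_a$ and $\eta_b$ of type $(1,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have
$$\eta_a=\frac{i}{\sqrt3}\big(a\,dw_0\wedge d\bar w_0-\sigma_1(a)\,dw_2\wedge d\bar w_1-\sigma_2(a)\,dw_1\wedge d\bar w_2\big).$$
Up to a positive factor, the eigenvalues are $a$ and $\pm|\sigma_1(a)|$. If $a<0$, exactly two of them are negative. By the index theorem for complex tori (\cite[Chapter 3]{bl}), $H^j(T,L)=0$ for $j\neq2$.

(2) We use a Galois argument, as in \cite[Lemma 1]{v1}. The six functions $z_k,\bar z_k$ are the embeddings of $M$, and ${\rm Gal}(M/\Q)$ permutes them. It is generated by complex conjugation and by $\sigma_1$, which sends $z_k$ to $z_{k+1}$ and $\bar z_k$ to $\bar z_{k-1}$.

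There are four orbits on unordered pairs of embeddings. One consists of the pairs $\{z_j,z_k\}$ and $\{\bar z_j,\bar z_k\}$. The others are
$$O_m=\big\{\{z_k,\bar z_{m-k}\}:k\in\Z/3\big\},\qquad m\in\Z/3.$$
Each orbit except $O_0$ contains a pair of holomorphic coordinates.

A class in $H^2(T,\Q)$ or in $H_2(T,\Q)$ has coordinates indexed by these pairs, and the pairs with nonzero coordinate form a union of orbits. For the class of an effective divisor or of a curve, this union can only be $O_0$. The Hermitian matrix of such a class, in the coordinates $w$, would then have zero entries in the places $(1,1)$ and $(2,2)$ and a nonzero entry in the place $(1,2)$. This is impossible, since the matrix is semipositive. So $T$ contains no divisors and no curves.

(3) We have $\eta_b(u,v)=\eta_a(\frac ba u,v)$, and $\eta_a$ is nondegenerate. So such a complex structure $J$ commutes with $b/a$ and with $\zeta$. These generate $M$, hence $J\in M\otimes\R=\C^3$. There are eight such elements with $J^2=-1$.
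\end{proof}

Set $\beta=\delta^2-1$. The construction rests on the following identity.

\begin{lem}\label{identity}
In $H^*(T,\Q)$ we have
$$e^{\eta_\delta}+e^{\eta_{\delta^2-\delta}}+e^{\eta_{-\delta^2}}=e^{\eta_\beta}+1+e^{\eta_{-\beta}}.$$
\end{lem}

\begin{proof}
Put $a^\sharp=\sigma_1(a)\sigma_2(a)$. The forms $e_k$ commute and have square zero, so
$$e^{\eta_a}=1+\sum_k\sigma_k(a)\,e_k+\sum_k\sigma_k(a^\sharp)\,e_{k+1}e_{k+2}+aa^\sharp\,e_0e_1e_2.$$
It remains to observe that, in each row of the following table, the two halves have the same sum.
$$\begin{array}{c|ccc|ccc}
a&\delta&\delta^2-\delta&-\delta^2&\beta&0&-\beta\\
a^\sharp&\delta^2&\delta^2+2\delta+2&2\delta&\delta^2+2\delta+1&0&\delta^2+2\delta+1\\
aa^\sharp&2&2&-4&3&0&-3
\end{array}$$
\end{proof}

Let $N$ be a holomorphic line bundle on $T$ with $c_1(N)=\eta_a/3$. The group $G$ acts on $N\otimes g^*N\otimes g^{2*}N$ by permuting the factors, and it acts trivially on the fibres over the fixed points. So this bundle descends to $W$. We do this for $a=1,\delta,\delta^2$ and take tensor products. We obtain holomorphic line bundles $L_a$ on $W$, for all $a\in\Z[\delta]$, with
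$$L_{a+b}\cong L_a\otimes L_b,\qquad c_1(q^*L_a)=\eta_a.$$

For $r\geq2$ consider the two lists of length $r+1$
\begin{align*}
A_r&=(\delta,\ \delta^2-\delta,\ -\delta^2;\ \ 0,\ \beta,\ \dots,\ (r-3)\beta),\\
A'_r&=(\beta,\ 0,\ -\beta;\ \ 0,\ \beta,\ \dots,\ (r-3)\beta),
\end{align*}
where the part after the semicolon is empty for $r=2$. Set
$$\cE_r=\bigoplus_{a\in A_r}L_a,\qquad \cE'_r=\bigoplus_{a\in A'_r}L_a.$$

We pull these bundles back to two smooth K\"ahler bases. The first is $\widetilde W$, obtained from $W$ by taking a fixed projective toric resolution at each of its $27$ singular points. The second is $Q=(T\times C)/G$, where $C$ is an elliptic curve on which $g$ acts by a translation of order three. In both cases $p$ denotes the natural map to $W$. We write $\PP(E)$ for the bundle of lines in $E$.

\begin{df}
For $n\geq5$ we let $X_n$ be the bundle $\PP(p^*\cE_{n-3})$ over $\widetilde W$. For $n\geq 6$ we let $V_n$ be the bundle $\PP(p^*\cE_{n-4})$ over $Q$.
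\end{df}

\begin{oss}
The manifold $X_n$ is simply connected. Indeed $\pi_1(W_{reg})=\Lambda\rtimes G$ is generated by the elements outside $\Lambda$. Each of these has a fixed point in $\Lambda_\R$, so it is conjugate to a loop near a singular point. Such loops are contractible in a toric resolution.
\end{oss}

\section{Admissible fibrations.}

The entries of $A_r$ are distinct real numbers. We enumerate them as $a_0>a_1>\dots>a_r$, and we put $\gamma_i=\eta_{a_i-a_{i-1}}$ for $1\leq i\leq r$.

\begin{df}
A vector bundle $E$ on $T$ is admissible if it has a filtration by holomorphic subbundles $0=E_{-1}\subset E_0\subset\dots\subset E_r=E$ whose quotients $N_i=E_i/E_{i-1}$ are line bundles with $c_1(N_i)-c_1(N_{i-1})=\gamma_i$.

A proper holomorphic map $P\to T$ is admissible if, over the complement of a finite set, it is isomorphic to $\PP(E)$ for an admissible $E$.
\end{df}

For example, $q^*\cE_r$ is admissible. Admissibility is invariant under translations of $T$.

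The bundle of complete flags of any $\PP^r$-bundle carries tautological line bundles $R_1,\dots,R_r$. For $\PP(E)$ these are the bundles ${\rm Hom}(N_{i-1},N_i)$ of the universal flag. Note also that removing a finite set from $T$ does not change $H^2(T,\Z)$.

\begin{lem}\label{crit}
Let $P\to T$ be a proper map which is a $\PP^r$-bundle outside a finite set $Z$. Suppose that over $T\setminus Z$ its flag bundle has a holomorphic section $\sigma$ with $c_1(\sigma^*R_i)=\gamma_i$ for all $i$. Then $P$ is admissible.
\end{lem}

\begin{proof}
The hyperplanes of the flags form a divisor of relative degree one. Hence $P=\PP(E^\circ)$ over $T\setminus Z$, for a vector bundle $E^\circ$ with a complete flag of subbundles. A punctured ball $U$ in $\C^3$ has $H^1(U,\hol)=0$ and $H^2(U,\Z)=0$. So on $U$ line bundles are trivial and their extensions split. Thus $E^\circ$, together with its flag, is trivial around each point of $Z$, and it extends to $T$.
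\end{proof}

The next proposition is the core of the proof of Theorem \ref{nondef}. The map $h$ in it is not assumed to be equivariant, or flat.

\begin{prop}\label{core}
Let $\cT\to S$ be a holomorphic family of complex tori $T_s$ over a connected manifold, with a fibrewise holomorphic action of $G$. Let $h:\cP\to\cT$ be a proper holomorphic map of complex spaces. Assume that $h$ is a $\PP^r$-bundle outside an analytic subset $\cZ\subset\cT$ which contains no fibre $T_s$, and write $P_s=h^{-1}(T_s)$.

Suppose that, for one point $s_0$, there is a $G$-equivariant isomorphism $T_{s_0}\cong T$ under which $P_{s_0}$ is admissible. Then $\cT\to S$ is equivariantly locally trivial. Moreover every $P_s$ is admissible, for the isomorphism $T_s\cong T$ obtained by continuation along any path.
\end{prop}

\begin{proof}
We may assume that $S$ is a disc $\Delta$ with coordinate $t$, that $s_0=0$, and that $T_0=T$. The fixed locus of $G$ is \'etale over $\Delta$, and we take one of its components as zero section.

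Let $\cA$ be the double dual of the direct image under $h$ of the sheaf of vertical vector fields. It is a coherent reflexive sheaf on the fourfold $\cT$. Outside $\cZ$ it is a bundle of Lie algebras isomorphic to $\fsl_{r+1}$, and the flag bundle of $\cP$ is its bundle of Borel subalgebras.

\medskip

{\bf STEP I.} {\em The conclusion holds for small $t$.}

Let $P_0\cong\PP(E)$ outside a finite set, with $E$ admissible. We first show that $\cA$ is locally free along $T$.

Since $\cA$ is reflexive, $\cA_0=\cA/t\cA$ is torsion free. It agrees with $\fsl(E)$ outside a finite set, so it embeds in $\fsl(E)$ with a cokernel $\mathcal{Q}$ of finite length. As $\dim T=3$, we get
$$\Ext^1_{\cT}(\cA,\hol_T)=\Ext^1_T(\cA_0,\hol_T)=\Ext^2_T(\mathcal{Q},\hol_T)=0.$$
By the long exact sequence, multiplication by $t$ is surjective on $\Ext^1(\cA,\hol_\cT)$ and injective on $\Ext^2(\cA,\hol_\cT)$.

The first sheaf therefore vanishes along $T$, by Nakayama's lemma. For a reflexive sheaf and $j\geq1$, the support of $\Ext^j$ has codimension at least $j+2$. So the second sheaf has stalks of finite length, on which $t$ is nilpotent, and it too vanishes along $T$. The higher $\Ext$ sheaves are zero for the same reason. Hence $\cA$ is locally free along $T$, and $\cA_0=\fsl(E)$.

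Now shrink $\Delta$. The Lie bracket extends across $\cZ$ by Hartogs' theorem, and on $T$ it is the bracket of $\fsl(E)$. Since semisimple Lie algebras are rigid, $\cA$ is a locally trivial bundle of Lie algebras. Its Borel subalgebras form a fibre bundle $\cF\to\cT$ which extends the flag bundle of $\cP$. The line bundles $R_i$ extend to $\cF$ as the line bundles of the simple roots. (The two orderings of the simple roots define an \'etale double cover of $\cT$, which is trivial because it is trivial over $T$.)

The filtration of $E$ is a section $\sigma_0$ of $\cF|_T$. Its normal bundle is filtered by the bundles ${\rm Hom}(N_i,N_j)$ with $i<j$. These have classes $\eta_{a_j-a_i}$ with $a_j-a_i<0$, so the normal bundle has $H^1=0$ by Lemma \ref{torus} (1). By Kodaira's stability theorem (\cite{kodstab}), a compact submanifold with this property extends to all nearby fibres of a family. So $\sigma_0$ deforms to sections $\sigma_t$ of $\cF|_{T_t}$.

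The holomorphic line bundles $\sigma_t^*R_i$ show that the classes $\gamma_i$ have type $(1,1)$ on $T_t$. The differences $a_i-a_{i-1}$ span a group of rank at least two. By Lemma \ref{torus} (3) and continuity, the complex structure of $T_t$ is constant. By Lemma \ref{crit}, $P_t$ is admissible.

\medskip

We return to the original disc. The period map of $\cT$ is constant on an open set, hence constant, so $\cT=T\times\Delta$. By Step I, the set of those $t$ for which $P_t$ is admissible is open.

\medskip

{\bf STEP II.} {\em This set is closed.}

After a change of coordinate, let $t_k\to0$ with each $P_{t_k}$ admissible. The sets $Z_t=\cZ\cap T_t$ are finite by Lemma \ref{torus} (2).

Let $m$ be the dimension of a Borel subalgebra. Outside $\cZ$, the map $\fb\mapsto\bigwedge^m\fb$ embeds the flag bundle into $\PP(\bigwedge^m\cA)$. The flag $\sigma_k$ of $P_{t_k}$ gives a subbundle $\fb_k$ of Borel subalgebras. Its determinant $D_k$ is a line bundle on $T$ of class $\sum_{i<j}\eta_{a_i-a_j}$, which does not depend on $k$. Since ${\rm Pic}^0(T)$ is compact, we may assume that $D_k$ converges to a line bundle $D$, within one holomorphic family of line bundles.

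The inclusion of $D_k$ extends, by Hartogs' theorem, to a nonzero section $s_k$ of $D_k^{-1}\otimes\bigwedge^m\cA$ over $T_{t_k}\setminus Z_{t_k}$. It takes values in the closed cone over the flag bundle.

Choose $\rho$ such that the balls of radius $2\rho$ around the points of $Z_0$ are embedded and disjoint. Let $K_\epsilon\subset T$ be the complement of the open balls of radius $\epsilon$. Fix continuous metrics on the families of bundles. We claim that, for $0<\epsilon<\rho$ and all large $k$,
$$\sup_{K_\epsilon}|s_k|\leq c_\epsilon\sup_{K_\rho}|s_k|,$$
with $c_\epsilon$ independent of $k$.

Indeed, $K_\epsilon$ misses $Z_{t_k}$ for large $k$. Take a point at distance $d\in[\epsilon,\rho]$ from $Z_0$, and a complex disc of radius $\lambda$ centred there and tangent to the sphere of radius $d$. This disc lies in $K_\epsilon$, and its boundary lies at distance $\sqrt{d^2+\lambda^2}$. For $\lambda$ small, depending only on $\epsilon$, our bundles are trivial on all such discs, with uniformly comparable norms. The claim follows by applying the maximum principle a bounded number of times.

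Normalize $s_k$ by $\sup_{K_\rho}|s_k|=1$. By Montel's theorem, a subsequence converges on compact subsets of $T\setminus Z_0$ to a nonzero section $s$ with values in the cone. This section extends to a section of the reflexive sheaf $\mathcal{G}=D^{-1}\otimes(\bigwedge^m\cA_0)^{\vee\vee}$ on $T$. Its zeros lie in the support of the cokernel of $s:\mathcal{G}^\vee\to\hol_T$, which is finite by Lemma \ref{torus} (2).

So, outside a finite set, $s$ defines a section $\sigma$ of the flag bundle of $P_0$, and $\sigma_k\to\sigma$ uniformly on compact sets. Since $H_2(T,\Z)$ is carried by such a compact set, $c_1(\sigma^*R_i)=\gamma_i$. By Lemma \ref{crit}, $P_0$ is admissible.
\end{proof}

\section{Deformations in the large.}

\begin{teo}\label{nondef}
\begin{enumerate}
\item No compact complex manifold which is deformation equivalent to $V_n$ is projective, or even Moishezon.
\item No manifold which is K\"ahler deformation equivalent to $X_n$ is projective.
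\end{enumerate}
\end{teo}

We shall use three known facts about projective space.
\begin{itemize}
\item A compact K\"ahler manifold diffeomorphic to $\PP^r$ is isomorphic to $\PP^r$ (\cite{hk}, \cite{yau}).
\item If one fibre of a proper holomorphic submersion over a connected manifold is $\PP^r$, then all fibres are (\cite{siu}).
\item Such a submersion is locally trivial (\cite{fg}).
\end{itemize}

\begin{proof}[Proof of (1)]
Let $r=n-4$. Consider the following property of a compact complex manifold $V$.

\medskip

$(*)$ We have $V=\widetilde V/G$ for a free action on a connected manifold $\widetilde V$. There are an elliptic curve $C'$, on which $g$ acts by a translation, and a surjective equivariant holomorphic map $\alpha:\widetilde V\to T\times C'$. The map $\alpha$ induces an isomorphism on $H^1(\,\cdot\,,\Z)$ and has general fibre $\PP^r$. It is admissible over some slice $T\times\{c\}$ which does not consist of critical values.

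\medskip

The manifold $V_n$ has property $(*)$, with $\widetilde V=\PP(q^*\cE_r)\times C$. A manifold with property $(*)$ is not Moishezon, since $T$ is not.

Every smooth family has local sections. So it suffices to consider a family $\cV\to\Delta$ with a section, such that $V_0$ has property $(*)$, and to show that every $V_t$ has it. The cover of $V_0$ extends to a $G$-cover $\widetilde\cV$ of $\cV$, and we write $\pi:\widetilde\cV\to\Delta$.

We construct the relative Albanese map from closed holomorphic $1$-forms, following Catanese (\cite{cat}). The sheaf
$$\mathcal{K}=\ker\big(d:\pi_*\Omega^1_{\widetilde\cV/\Delta}\to\pi_*\Omega^2_{\widetilde\cV/\Delta}\big)$$
is coherent and torsion free, hence free.

To compute its rank, note that the relative anticanonical map makes $\widetilde V_0$ bimeromorphic to a space which is projective over $T\times C'$. So $\widetilde V_0$ is bimeromorphic to a K\"ahler manifold and has a Hodge decomposition. For small $t$ the Fr\"olicher spectral sequence of $\widetilde V_t$ then degenerates at $E_1$, with $h^{1,0}=4$. Thus $\mathcal{K}$ has rank $4$.

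A section of $\mathcal{K}$ which vanishes on the fibre over $t_1$ is divisible by $t-t_1$ in $\mathcal{K}$. Hence a basis of $\mathcal{K}$ gives four independent closed holomorphic $1$-forms on {\em every} fibre. Pluriharmonic functions on a compact manifold are constant, so these forms and their conjugates are a basis of $H^1(\widetilde V_t,\C)$. Integrating them from the section, we obtain a holomorphic map from $\widetilde\cV$ to a family of $4$-dimensional tori, on which $G$ acts.

The lattice of this family is the direct sum of $\ker(1+g+g^2)$ and $\ker(1-g)$, because this holds for $t=0$. So the map takes the form
$$\alpha:\widetilde\cV\to\cT\times_\Delta\cC,$$
where $T_0=T$ and $\cC$ is a family of elliptic curves on which $G$ acts by translations.

The pull back under $\alpha_0$ of the class of a point is nonzero, since its product with $c_1(\widetilde V_0)^r$ is $(r+1)^r$. This is a topological condition, so every $\alpha_t$ is surjective. Hence the analytic set $\cZ$ of critical values of $\alpha$ contains no $T_t\times C_t$. Its complement is connected, and over it $\alpha$ is a $\PP^r$-bundle by the facts recalled above.

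Let $S\subset\cC$ be the set of those $(t,c)$ for which $T_t\times\{c\}\not\subset\cZ$. It is the complement of an analytic subset, and it meets every $C_t$. In particular $S$ is connected. Proposition \ref{core}, applied to $\cT\times_\Delta S\to S$, shows that every $V_t$ has property $(*)$.
\end{proof}

For the simply connected examples we need a substitute for the Albanese map.

\begin{lem}\label{extend}
Let $\cX\to\Delta$ be a family of simply connected compact K\"ahler manifolds, and let $f:X_0\to W$ be a surjective holomorphic map with general fibre $\PP^r$. After shrinking $\Delta$, there is a family of tori $\cT\to\Delta$ with $G$-action, with $T_0=T$, such that $f$ extends to a holomorphic map $F:\cX\to\cT/G$ over $\Delta$. The base change of $F$ to $\cT$ is a $\PP^r$-bundle outside an analytic set which contains no fibre $T_t$.
\end{lem}

\begin{proof}
We have $f_*\hol_{X_0}=\hol_W$. The sheaf $R^1f_*\hol_{X_0}$ has finite support, by Lemma \ref{torus} (2). The Leray spectral sequence gives an exact sequence
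$$0=H^1(X_0,\hol)\to H^0(W,R^1f_*\hol)\to H^2(W,\hol)\to H^2(X_0,\hol).$$
Let $\widehat X$ be a K\"ahler resolution of the main component of $X_0\times_WT$. A surjective map of compact K\"ahler manifolds is injective on cohomology, so $H^2(W,\hol)=H^2(T,\hol)^G$ injects into $H^2(\widehat X,\hol)$. This injection factors through $H^2(X_0,\hol)$. Hence $R^1f_*\hol_{X_0}=0$.

By \cite[Proposition 11.4]{km}, a map of compact complex spaces with $f_*\hol=\hol$ and $R^1f_*\hol=0$ extends, along any small deformation of its source, to a map to a deformation of its target. Isolated quotient singularities of dimension at least three are rigid (\cite{sch}), so this deformation of $W$ is locally trivial. The cover $T\to W$ therefore extends to a smooth family $\cT$ with $G$-action. Its fibres are small deformations of $T$, hence tori.

Let $\cZ\subset\cT$ be the union of the fixed locus of $G$ and of the preimage of the critical values of $F$. It does not contain $T_0$, so after shrinking $\Delta$ it contains no fibre. Over its complement the fibres are K\"ahler and diffeomorphic to $\PP^r$, so they form a $\PP^r$-bundle.
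\end{proof}

\begin{proof}[Proof of Theorem \ref{nondef} (2)]
Let $r=n-3$. Call a holomorphic map $f:X\to W$ {\em admissible} if $X\times_WT\to T$ is admissible. The manifold $X_n$ has an admissible map to $W$. A manifold with such a map is not projective, since $W$ is not Moishezon.

Let $\cX\to\Delta$ be a family of simply connected compact K\"ahler manifolds, and identify the cohomology groups of its fibres. Suppose that one fibre has an admissible map, and let $\phi$ be the homomorphism which it induces on $H^*(W,\Q)$. Let $\Sigma$ be the set of those $t$ for which there is an admissible $f_t:X_t\to W$ with $f_t^*=\phi$.

It suffices to show that $\Sigma=\Delta$. The set $\Sigma$ is open, by Lemma \ref{extend} and Proposition \ref{core}. To see that it is closed, let $t_k\in\Sigma$ converge to a point, which we may take to be $0$, and write $f_k=f_{t_k}$.

\medskip

{\bf STEP I.} {\em A subsequence of $(f_k)$ converges uniformly to a holomorphic map $f:X_0\to W$.}

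Let $\Gamma_k\subset X_{t_k}\times T$ be the preimage of the graph of $f_k$. It is a $G$-invariant cycle of dimension $n$. As a correspondence it acts by $3\phi$ on $H^*(T,\Q)^G=H^*(W,\Q)$, and by zero on the other isotypic part. So its rational class does not depend on $k$.

Near $t=0$ the fibres carry a smooth family of K\"ahler forms (\cite{ks}). Hence the volumes of the $\Gamma_k$ are bounded. By Bishop's theorem (\cite{bi}), a subsequence converges to a $G$-invariant effective cycle $\Gamma$ in $X_0\times T$ of the same class, and the supports converge in the Hausdorff sense.

By Lemma \ref{torus} (2), we can write $\Gamma=\Gamma'+D\times T$. Here the components of $\Gamma'$ dominate $X_0$, and $D$ is an effective cycle of codimension three in $X_0$. The correspondence $D\times T$ acts by zero in degrees below $6$.

Over a general point of $X_0$, the cycle $\Gamma'$ is a $G$-invariant zero-cycle of degree three. It is not supported on the fixed points, since $\phi\neq0$ on $H^2$. So it is a single orbit, and $\Gamma'$ comes from a meromorphic map $f:X_0\dashrightarrow W$.

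This map is holomorphic. Indeed, resolve it by blowing up $X_0$. The fibres of the blow-up map are connected and projective, so by Lemma \ref{torus} (2) they are sent to points of $W$.

Now $f^*=\phi$ on $H^2(W,\Q)$. Both are ring homomorphisms, and $H^6(W,\Q)$ is spanned by a cube, so they agree on $H^6$ as well. Therefore $[D]=0$, and $D=0$ because $X_0$ is K\"ahler. Thus $\Gamma=\Gamma'$, the maps $f_k$ converge uniformly to $f$, and $f^*=\phi$. In particular $f$ is surjective.

\medskip

{\bf STEP II.} {\em We have $0\in\Sigma$.}

Near a regular fibre of $f$ the convergence is $C^\infty$. So this fibre is diffeomorphic to a regular fibre of $f_k$. Being K\"ahler, it is isomorphic to $\PP^r$.

By Lemma \ref{extend}, $f$ extends to $F:\cX\to\cT/G$ near $0$. Fix a large $k$, and let $F_k:X_{t_k}\to T_{t_k}/G$ be the restriction of $F$. The maps $F_k^*$ and $f_k^*$ have the same image in $H^2(X_{t_k},\R)$. A connected analytic subset is contracted to a point by one of the two maps exactly when this image restricts to zero on it, as one sees by pulling back a flat K\"ahler class. Both maps have connected fibres and normal targets. So there is an isomorphism $v:T_{t_k}/G\to W$ with $v\circ F_k=f_k$.

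The lattice $\Lambda$ is the unique maximal abelian normal subgroup of $\pi_1(W_{reg})$. Hence $v$ lifts to an isomorphism $T_{t_k}\to T$ which normalizes $G$. The lift is equivariant, because $g$ and $g^{-1}$ have different eigenvalue multiplicities.

Proposition \ref{core} now applies with $s_0=t_k$. It continues $v$ to an automorphism $v_0$ of $W$ such that $v_0\circ f$ is admissible and induces $\phi$. So $0\in\Sigma$.
\end{proof}

\section{The symplectomorphism.}

\begin{teo}\label{symp}
Let $X$ be one of the manifolds $V_n$, $X_n$. There are a projective manifold $Y$ and K\"ahler forms $\omega_X$, $\omega_Y$ such that $(X,\omega_X)$ and $(Y,\omega_Y)$ are symplectomorphic.
\end{teo}

We first replace the vector bundle, and then the torus.

\begin{lem}\label{top}
The bundles $\cE_r$ and $\cE'_r$ are isomorphic as topological complex vector bundles on $W$.
\end{lem}

\begin{proof}
It suffices to treat $r=2$. Both bundles then have trivial determinant. They have the same rational Chern classes, by Lemma \ref{identity} and the injectivity of $q^*$ on $H^*(W,\Q)$.

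We claim that $H^4(W,\Z)$ and $H^6(W,\Z)$ are torsion free. By Lefschetz duality they are $H_2(W_{reg},\Z)$ and $H_0(W_{reg},\Z)=\Z$. The universal cover of $W_{reg}$ is $4$-connected, so the first group is $H_2(\Lambda\rtimes G,\Z)$.

In the Hochschild--Serre spectral sequence we have $H_2(G,\Z)=0$, and $H_1(G,\Lambda)=0$ because $\Lambda^G=0$. So the group in question is the quotient of the coinvariants $(\bigwedge^2\Lambda)_G$ by a torsion subgroup. As $G$-modules,
$$\Lambda\cong\Z[\zeta]^3,\qquad {\textstyle\bigwedge^2}\Lambda\cong\Z^3\oplus(\Z[\zeta]\otimes_\Z\Z[\zeta])^3.$$
The map $x\otimes y\mapsto x\bar y$ identifies the coinvariants of $\Z[\zeta]\otimes_\Z\Z[\zeta]$ with $\Z[\zeta]$. This proves the claim.

Hence the integral Chern classes agree. The homotopy groups of $SU(3)$ in degrees at most $5$ vanish, except for $\pi_3=\pi_5=\Z$. The first obstruction to an isomorphism is, up to sign, the difference of the classes $c_2$. The only other obstruction lies in $H^6(W,\Z)$, and its double is, up to sign, the difference of the classes $c_3$. So both vanish.
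\end{proof}

In what follows, lines in $\Lambda_\R=\C^3$ are complex lines for the coordinates $z$, and $I$ is multiplication by $i$ in these coordinates. Orthogonal complements refer to $H=H_\beta$. Since $\beta>0$, the form $H$ is positive on the $z_0$-axis $\ell_0$, and it has signature $(1,1)$ on $\ell_0^\perp=\{z_0=0\}$.

For an $H$-positive line $\ell$, let $T_\ell$ be the torus $\Lambda_\R/\Lambda$ with the complex structure which is $I$ on $\ell$ and $-I$ on $\ell^\perp$. Then $T_{\ell_0}=T$. The group $G$ acts holomorphically on each $T_\ell$, and $\eta_\beta$ has type $(1,1)$ on it.

\begin{lem}\label{lines}
There are lines $\ell_k\to\ell_0$ and constant $G$-invariant $2$-forms $\omega_k\to\omega_\infty$ such that
\begin{itemize}
\item $T_{\ell_k}$ is projective;
\item $\omega_k$ is a K\"ahler form both on $T$ and on $T_{\ell_k}$;
\item $\omega_\infty$ is a K\"ahler form on $T$.
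\end{itemize}
\end{lem}

\begin{proof}
Let $\nu\subset\ell_0^\perp$ be an $H$-negative line, and put $U=\ell_0+\nu$. Then $H$ has signature $(1,1)$ on $U$ and is positive on $U^\perp$. Let $H^\nu$ be the orthogonal sum of $H|_U$ and $-H|_{U^\perp}$.

For every $H$-positive line $\ell\subset U$, the spaces $\ell$ and $\ell^\perp$ are orthogonal for $H^\nu$ too. Moreover $H^\nu$ is positive on $\ell$ and negative definite on $\ell^\perp$. So $\omega^\nu=-{\rm Im}\,H^\nu$ is a K\"ahler form on all these $T_\ell$, including $T$. It is $G$-invariant and depends continuously on $\nu$.

Suppose that $\ell$ contains a nonzero element of $M$. Since $H$ is $K$-valued on $M$, the plane $\ell^\perp$ is also defined over $K$. So $T_\ell$ is isogenous to a product of three elliptic curves, and it is projective.

Such lines are dense. Fix a negative line $\nu_\infty\subset\ell_0^\perp$. We can then choose such lines $\ell_k\neq\ell_0$, tending to $\ell_0$, so that $\nu_k=(\ell_0+\ell_k)\cap\ell_0^\perp$ tends to $\nu_\infty$. Take $\omega_k=\omega^{\nu_k}$ and $\omega_\infty=\omega^{\nu_\infty}$.
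\end{proof}

\begin{proof}[Proof of Theorem \ref{symp}]
Write $X=\PP(E)$ with $E=p^*\cE_r$ over $B$, where $B$ is $\widetilde W$ or $Q$. Repeating the construction of $B$ with $T_\ell$ in place of $T$, we obtain a differentiable family of complex manifolds $B_\ell$, for $\ell$ near $\ell_0$. We identify all of them smoothly with $B$. The manifolds $B_{\ell_k}$ are projective.

The manifold $B$ has a K\"ahler form $\omega$ in a class $p^*[\omega_\infty]+d$. For $B=\widetilde W$ we take for $d$ a small relatively ample combination of exceptional divisors. For $B=Q$ we take the class of a flat area form on $C$. In both cases $d$ has type $(1,1)$ on every $B_\ell$. So the class
$$\kappa_k=p^*[\omega_k]+d$$
has type $(1,1)$ both on $B$ and on $B_{\ell_k}$, and $\kappa_k\to[\omega]$.

By \cite{ks}, the form $\omega$ extends to a smooth family of K\"ahler forms on the $B_\ell$, and harmonic projection depends continuously on $\ell$. The harmonic representatives of $\kappa_k$ on $B$ and on $B_{\ell_k}$ have type $(1,1)$, and both converge uniformly to $\omega$.

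Fix a large $k$, and call these representatives $\tau_0$ and $\tau_1$. They are K\"ahler forms on $B$ and on $B_{\ell_k}$ respectively. The forms $\tau_s=(1-s)\tau_0+s\tau_1$, for $0\leq s\leq1$, are symplectic and cohomologous.

The first Chern class of $p^*L_\beta$ has type $(1,1)$ on $B_{\ell_k}$, so this line bundle has a holomorphic structure there. Since $\cE'_r$ is a sum of powers of $L_\beta$, we obtain a holomorphic bundle $E'$ on $B_{\ell_k}$ with the topological type of $p^*\cE'_r$. Let $Y=\PP(E')$. This is a projective manifold.

By Lemma \ref{top} we may identify $E$ and $E'$ as smooth Hermitian bundles. This identifies $X$ and $Y$ with one smooth bundle $\pi:P\to B$. Let $\nabla_0$ and $\nabla_1$ be the two Chern connections, and put $\nabla_s=(1-s)\nabla_0+s\nabla_1$.

Each $\nabla_s$ induces a unitary connection on the tautological line bundle of $P$. Let $\theta_s$ be the first Chern form of its dual. The forms $\theta_s$ are closed and cohomologous, and they restrict to the Fubini--Study form on the fibres. As in Thurston's construction (\cite{th}), for small $\epsilon>0$ all the forms
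$$\Omega_s=\pi^*\tau_s+\epsilon\,\theta_s,\qquad0\leq s\leq1,$$
are symplectic, $\Omega_0$ is K\"ahler on $X$, and $\Omega_1$ is K\"ahler on $Y$. Their class does not depend on $s$. By Moser's theorem (\cite{mo}), $(X,\Omega_0)$ and $(Y,\Omega_1)$ are symplectomorphic.
\end{proof}

\section{Final comments.}

The obstruction in our examples is invisible to Hodge theory as well. By Lemma \ref{top}, the manifolds $\PP(p^*\cE_r)$ and $\PP(p^*\cE'_r)$ over the same base $B$ have the same integral cohomology ring, with the same Hodge structures and Chern classes. By the proof of Theorem \ref{symp}, these Hodge structures are limits of those of projective manifolds.

The symplectic class in Theorem \ref{symp} cannot be rational, by Kodaira's embedding theorem.

Two questions remain open. First, we do not know whether the simply connected manifolds $X_n$ can be joined to a projective manifold through non-K\"ahler manifolds. For $V_n$ this is excluded by Theorem \ref{nondef} (1).

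Second, no examples exist in dimension at most three, by \cite{kod} and \cite{lin}, while ours begin in dimension five. We do not know whether every compact K\"ahler fourfold which is diffeomorphic to a projective manifold can be deformed to one.

\end{document}
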